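\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{a4wide}
\usepackage{hyperref}

\title[Forests, Pseudoforests and the Strong Nine Dragon Tree Conjecture]{On Forests, Pseudoforests and the Strong Nine Dragon Tree Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{conj}[equation]{Conjecture}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{obs}[equation]{Observation}
\numberwithin{equation}{section}

\DeclareMathOperator{\mad}{mad}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\cell}{cell}
\DeclareMathOperator{\load}{load}
\DeclareMathOperator{\body}{body}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}

\begin{document}
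\begin{abstract}
We prove the Strong Nine Dragon Tree Conjecture: for all positive integers $k$ and $d$, a graph of fractional arboricity at most $k+\frac{d}{k+d+1}$ decomposes into $k+1$ forests, one of which has at most $d$ edges in each component. More generally, we allow any prescribed number of the other $k$ parts to be pseudoforests, and give a sharp sparsity condition in each case. This contains the pseudoforest analogue of the conjecture, and settles the overfull version proposed by Mies and Moore.
\end{abstract}

\maketitle

\section{Introduction}

Graphs in this paper are finite and loopless, and parallel edges are allowed. We write $v(G)$ and $e(G)$ for the numbers of vertices and edges of $G$. A \textit{decomposition} of $G$ is a list of spanning subgraphs whose edge sets partition $E(G)$. A \textit{pseudoforest} is a graph with at most one cycle in each component, or equivalently a graph which can be oriented with all out-degrees at most one. The \textit{fractional arboricity} and the \textit{maximum average degree} of $G$ are
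\[\Gamma_f(G)=\max_{H\subseteq G,\ v(H)>1}\frac{e(H)}{v(H)-1}
\qquad\text{and}\qquad
\mad(G)=\max_{H\subseteq G,\ v(H)>0}\frac{2e(H)}{v(H)}.\]
Throughout, $k$ and $d$ are positive integers.

Nash-Williams \cite{NW} proved that $G$ decomposes into $k$ forests exactly when $\Gamma_f(G)\le k$. If $\Gamma_f(G)$ is only a little larger than $k$, one expects that the additional forest can be made very sparse. Montassier, Ossona de Mendez, Raspaud and Zhu made this precise.

\begin{conj}[Strong Nine Dragon Tree Conjecture, \cite{MORZ}]\label{sndt}
If $\Gamma_f(G)\le k+\frac{d}{k+d+1}$, then $G$ decomposes into $k+1$ forests, one of which has at most $d$ edges in each component.
\end{conj}

The weaker statement, in which the last forest need only have maximum degree at most $d$, is the Nine Dragon Tree Theorem of Jiang and Yang \cite{JY}. Conjecture \ref{sndt} was proved for $d=1$ by Yang \cite{Yang}, for $(k,d)=(1,2)$ by Kim, Kostochka, West, Wu and Zhu \cite{KKWWZ}, and by Mies and Moore first for $d\le k+1$ \cite{MM1} and then for $d\le 2(k+1)$ \cite{MM2}. For general $d$, Mies and Moore \cite{MMapprox} obtained components with at most $d+\frac k2\big(\frac{d}{k+1}\big)^2$ edges.

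The results of \cite{MM2} hold under a weaker hypothesis. Let
\[\beta(H)=(k+1)(k+d)v(H)-(k+d+1)e(H).\]
The hypothesis of Conjecture \ref{sndt} says that $\beta(H)\ge(k+1)(k+d)$ for every nonempty subgraph $H$, and $G$ is called \textit{$(k,d)$-sparse} if we only have $\beta(H)\ge k^2$. Mies and Moore proposed the following overfull version of the conjecture. They proved it for $d\le2(k+1)$, and in \cite{MMoverfull} they proved its maximum degree analogue.

\begin{conj}[\cite{MM2}]\label{overfull}
If $G$ is $(k,d)$-sparse and $\Gamma_f(G)\le k+1$, then $G$ decomposes into $k+1$ forests, one of which has at most $d$ edges in each component.
\end{conj}

More is known for pseudoforests. By a theorem of Hakimi \cite{Hakimi}, $G$ decomposes into $k$ pseudoforests exactly when $\mad(G)\le2k$. Fan, Li, Song and Yang \cite{FLSY} proved the pseudoforest analogue of the Nine Dragon Tree Theorem. Grout and Moore proved the analogue of Conjecture \ref{sndt}, for $d\le 2k+2$ in \cite{GM1} and later for all $d$.

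\begin{thm}[\cite{GM2}]\label{pseudo}
If $\mad(G)\le 2k+\frac{2d}{k+d+1}$, then $G$ decomposes into $k+1$ pseudoforests, one of which has at most $d$ edges in each component.
\end{thm}

The hypothesis here says that $\beta(H)\ge0$ for all $H$. Mies, Moore and Smith-Roberge \cite{MMS} showed that the last pseudoforest can moreover be taken to be a forest, and found the optimal bound on the diameter of its components. We do not study diameters. Our result is a common strengthening of the three statements displayed above.

\begin{thm}\label{main}
Let $j\in\{0,\dots,k\}$. Suppose that $G$ decomposes into $j+1$ forests and $k-j$ pseudoforests, and that
\[\beta(H)>(k+1)(j-1)\]
for every nonempty subgraph $H$ of $G$. Then $G$ has a decomposition into $j+1$ forests and $k-j$ pseudoforests in which one of the forests has at most $d$ edges in each component.
\end{thm}

Taking $j=k$ and using the theorem of Nash-Williams, we obtain:

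\begin{cor}
Conjectures \ref{sndt} and \ref{overfull} are true for all $k$ and $d$.
\end{cor}

For $j=0$ the first hypothesis follows from the second (Observation \ref{jzero}), so Theorem \ref{main} also implies Theorem \ref{pseudo}.

The strict inequality cannot be relaxed, for any $k$, $d$ and $j$. Take a star with $s=k+d-j+1$ leaves and replace each edge by $k+1$ parallel edges. This graph decomposes into $k+1$ trees, and all of its nonempty subgraphs satisfy $\beta(H)\ge(k+1)(k+d-s)=(k+1)(j-1)$. However, $j$ forests and $k-j$ pseudoforests cover at most $ks+k-j$ of its edges. At least $d+1$ edges remain, and they share a vertex.

Section 2 contains the proof, which we now outline. We use the framework developed in \cite{FLSY,Yang,JY,GM1,GM2}. The last forest is red, the other parts are blue, and we explore the graph along blue arcs from an oversized red component. It suffices to show that the small red components we meet are paid for by the large ones. For pseudoforests this is done with a flip, which moves a piece of a large component to a small one. For forests, a flip may close a blue cycle. We allow this, and let the small component keep growing backwards along the cycle, taking a piece from each large component it reaches. The resulting colouring need not be a valid decomposition, and we use it only for counting. If some large component gives away too much, we undo flips until no blue cycle is left, using cycle popping as in Wilson's algorithm \cite{Wilson}. The flips which survive then yield a better decomposition than the one we started with.

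\section{Decomposing sparse graphs into forests and pseudoforests}

The proof has four parts. We first choose a counterexample and say what it means to improve it. Next we define flips and explain how to undo them. The third part shows how flips give an improvement, and the last part is the count.

Put
\[n=d+1\qquad\text{and}\qquad\mu=\frac{k+d+1}{k+1}.\]
We want every component of the last forest to have at most $n$ vertices. Note that $n-\mu=k(\mu-1)$ and $2\mu\le n+1$. We will often use that an integer less than $\mu$ is at most $n/2$, and an integer less than $2\mu$ is at most $n$. A \textit{centre} of a tree $K$ is a vertex whose deletion leaves components with at most $v(K)/2$ vertices each. Every tree has one.

\subsection{Choosing the counterexample}

We use the matroid union theorem (see \cite{Oxley}). If $M_1,\dots,M_s$ are matroids on $E$, then the sets $I_1\cup\dots\cup I_s$ with $I_b$ independent in $M_b$ are the independent sets of a matroid, whose rank is
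\begin{equation}\label{union}
\min_{Q\subseteq E}\Big(|E\setminus Q|+\sum_{b=1}^s\rk_{M_b}(Q)\Big).
\end{equation}
Forests and pseudoforests are the independent sets of the graphic and the bicircular matroid, respectively. A connected graph $H$ which is not a tree has rank $v(H)-1$ in the former and $v(H)$ in the latter.

\begin{obs}\label{jzero}
If $\beta(H)>-(k+1)$ for all nonempty $H\subseteq G$, then $G$ decomposes into a forest and $k$ pseudoforests.
\end{obs}

\begin{proof}
The hypothesis gives $e(H)\le(k+1)v(H)-1$. Applying this to the components of $(V(G),Q)$ which are not trees shows that \eqref{union} equals $e(G)$.
\end{proof}

We write decompositions as $(B_1,\dots,B_k,F)$, where $B_1,\dots,B_j$ and $F$ are forests and $B_{j+1},\dots,B_k$ are pseudoforests. The edges of $F$ are \textit{red} and all others are \textit{blue}. The decomposition is \textit{full} if $B_1,\dots,B_j$ are spanning trees and $B_{j+1},\dots,B_k$ have $v(G)$ edges each.

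\begin{lemma}\label{full}
It suffices to prove Theorem \ref{main} for graphs which have a full decomposition, with the requirement that the resulting decomposition is also full.
\end{lemma}

\begin{proof}
Take any decomposition and extend its set of blue edges to a base of the union of $j$ graphic and $k-j$ bicircular matroids. The remaining edges still form a forest, so we get a new decomposition $(B_1,\dots,B_k,F)$. Let $Q$ attain the minimum in \eqref{union}. Then $Q$ contains every red edge, and $E(B_b)\cap Q$ is a base of $Q$ in $M_b$ for every $b$.

Let $H$ be a component of $(V(G),Q)$ containing a red edge. It is not a tree, since otherwise $B_1$ would contain all of its edges. Hence the decomposition restricts to a full decomposition of $H$. Replacing this by any other full decomposition of $H$ exchanges one base of $E(H)$ for another in each $M_b$, and so keeps each $B_b$ independent. The graphs $H$ are vertex disjoint, so we may treat them one at a time.
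\end{proof}

Suppose from now on that $G$ is a counterexample to the statement in Lemma \ref{full}. Choose a full decomposition which minimizes the largest number $N$ of vertices in a red component, and subject to this the number of red components with $N$ vertices. Then $N>n$. Fix a red component $R$ with $N$ vertices, and a centre $r$ of $R$.

Digraphs $B_1,\dots,B_k$ on $V(G)$ are \textit{proper} if $B_1,\dots,B_j$ are spanning trees directed towards $r$, and every vertex has out-degree one in each of $B_{j+1},\dots,B_k$. The blue graphs of a full decomposition can always be oriented so that they are proper.

\begin{definition}
Given such an orientation, a \textit{legal order} is a sequence $(R_1,\dots,R_t)$ of distinct red components with $R_1=R$, such that each $R_i$ with $i\ge2$ is entered by a blue arc from an earlier component, and no blue arc leaves $W=V(R_1)\cup\dots\cup V(R_t)$.
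\end{definition}

A sequence which satisfies all but the last condition can be extended to a legal order. Consider all full decompositions which attain the two minima above and have $R$ as a red component, with all their proper orientations and legal orders. Choose these so that $(v(R_1),\dots,v(R_t),0,0,\dots)$ is lexicographically smallest. From here on, $(B_1,\dots,B_k,F)$ and $(R_1,\dots,R_t)$ denote this choice.

For $i\ge 2$ fix a blue arc $(u_i,w_i)$ from an earlier component to $R_i$, called the \textit{entry arc} of $R_i$. Put $w_1=r$. We call $R_i$ \textit{small} if $v(R_i)<\mu$, and \textit{large} otherwise. Let $\cC_b$ be the set of small components whose entry arc lies in $B_b$. For every component $K$ of $F$, fix a centre $z_K$, with $z_R=r$.

\begin{definition}
Let $1\le i\le t$. An \textit{$i$-improvement} is a partition of $E(G)$ into oriented graphs $B'_1,\dots,B'_k$ and a forest $F'$ with the following properties.
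\begin{enumerate}
\item[(I1)] No component of $F'$ has more than $N$ vertices. The number of components with $N$ vertices is no larger than in $F$, and is smaller if $i=1$.
\item[(I2)] $R_1,\dots,R_{i-1}$ are components of $F'$, and for each $b$, every arc of $B_b$ with its tail in one of them is an arc of $B'_b$.
\item[(I3)] One of the following holds.
\begin{enumerate}
\item[(a)] $B'_1,\dots,B'_k$ are proper, and the component of $F'$ containing $w_i$ has fewer vertices than $R_i$.
\item[(b)] We have $i\ge2$, and $B'_1,\dots,B'_k$ become proper when a new arc $(w_i,r)$ is added to some $B'_c$. If $c\le j$, then $B'_c$ has no directed path from $R_1\cup\dots\cup R_{i-1}$ to $w_i$.
\end{enumerate}
\end{enumerate}
\end{definition}

The next lemma is a form of the special path argument of Jiang and Yang \cite{JY}; see also \cite{MM1,MMapprox}.

\begin{lemma}\label{noimprovement}
There is no $i$-improvement for any $i$.
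\end{lemma}

\begin{proof}
Take one with $i$ minimum. Suppose that (a) holds. By (I1) and our choice of $F$, the forest $F'$ attains the same two minima as $F$, and $i\ge2$. By (I2) the entry arcs of $R_2,\dots,R_i$ survive. So $R_1,\dots,R_{i-1}$, followed by the new component of $w_i$, extends to a lexicographically smaller legal order, a contradiction.

Suppose that (b) holds. By (I2), the arc $(u_i,w_i)$ lies in some $B'_b$. Delete it from $B'_b$ and add $(w_i,u_i)$ to $B'_c$. If $c\le j$, then $u_i$ had no directed path to $w_i$ in $B'_c$, so $b\ne c$ and $B'_c$ becomes a spanning tree. Now the only missing arc is an arc of $B'_b$ leaving $u_i$. If $b>j$, let $D=\{u_i\}$. If $b\le j$, let $D$ be the set of vertices with a directed path to $u_i$ in $B'_b$; in this case $r\notin D$. By reversing a path inside $D$, we can arrange for any chosen vertex of $D$ to be the one which lacks an arc.

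Let $l$ be least such that $R_l$ meets $D$. Then $l<i$. If $l\ge2$ and $w_l\in D$, we obtain an $l$-improvement of type (b). Otherwise $V(R_l)\not\subseteq D$, so some edge of $R_l$ has exactly one end in $D$. Move this edge to $B'_b$, directed out of $D$. This splits $R_l$ and gives an $l$-improvement of type (a). Both outcomes contradict the choice of $i$.
\end{proof}

For a large component $K$, define
\[m(K)=\max\{n,v(K)\}\qquad\text{and}\qquad\kappa(K)=\max\{0,\ v(K)-m(K)-1+\mu\}.\]
We think of $\kappa(K)$ as the number of vertices which $K$ can spare for each blue graph.

\subsection{Flipping and unflipping}

We begin with the blue pseudoforests, where a single flip is enough. The argument is essentially that of Grout and Moore \cite{GM2}.

\begin{lemma}\label{pseudocount}
If $b>j$, then $\displaystyle\sum_{A\in\cC_b}(\mu-v(A))\le\sum_{K\text{ large}}\kappa(K)$.
\end{lemma}

\begin{proof}
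Let $A\in\cC_b$ have entry arc $(x,y)$, where $x$ lies in $K=R_i$. To flip $x$ on a red edge $e$ incident to $x$, colour $(x,y)$ red and put $e$ in $B_b$, directed away from $x$. This joins $A$ to the component of $K-e$ containing $x$. It is an $i$-improvement if the joined component has fewer than $N$ vertices and the new component of $w_i$ is smaller than $K$.

Suppose that $v(K)+v(A)\le n$, so that $i\ge2$. If $x\ne w_i$, flip $x$ on its edge towards $w_i$. If $x=w_i$, just colour $(x,y)$ red. We get an improvement of type (a) or (b), respectively. Hence $v(K)+v(A)\ge m(K)+1$. It follows that $K$ is large and $\mu-v(A)\le\kappa(K)$.

It remains to show that no other $A'\in\cC_b$ has the tail $x'$ of its entry arc in $K$. Suppose one does; then $x'\neq x$. If $x$ is not on the path from $w_i$ to $z_K$, then flipping $x$ on its edge towards $z_K$ is an improvement, as the joined component has at most $N/2+n/2<N$ vertices. So $x$, and likewise $x'$, lies on this path. Say $x$ is the closer to $w_i$. Let $e$ be the edge from $x$ towards $z_K$, and let $S$ be the component of $K-e$ containing $x$. Flipping $x$ on $e$ is not an improvement, so $v(S)+v(A)\ge v(K)$. Thus at most $n/2$ vertices of $K$ lie outside $S$. Now flipping $x'$ on its edge towards $w_i$ gives a joined component with at most $n$ vertices, and is an improvement.
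\end{proof}

Our main task is to prove a similar inequality for the blue trees. Until the end of the proof of Lemma \ref{treecount}, fix $b\le j$ and put $T=B_b$. Direct each component of $F$ towards its centre. Every vertex other than $r$ has an outgoing \textit{$T$-arc}, and every vertex other than the fixed centres has an outgoing \textit{$F$-arc}. The \textit{ascent} of a vertex $v$ is the directed path in $F$ from $v$ to the centre of its component, including both ends.

\begin{definition}
A \textit{position} assigns to each small component $A$ a possibly empty list of vertices, called the \textit{terminals} of $A$. Each terminal is declared to be either \textit{flipped} or a \textit{hole}. We require the following.
\begin{enumerate}
\item The terminals in all lists are distinct, lie in large components, and differ from $r$. No centre $z_K$ is flipped. Only the last terminal of a list may be a hole.
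\item The $T$-arc of the first terminal of $A$ is the entry arc of $A$. The $T$-arc of every later terminal of $A$ ends in $A$ or at an earlier terminal of $A$.
\end{enumerate}
The \textit{blue digraph} $\cB$ of the position consists of the $F$-arcs of the flipped vertices and the $T$-arcs of the vertices which are not terminals. The \textit{red graph} $\cR$ consists of the other edges of $T\cup F$. Both have vertex set $V(G)$.
\end{definition}

Thus the two arcs leaving a flipped vertex trade colours, while a hole has no outgoing arc in $\cB$. Both $\cB$ and $\cR$ may contain cycles.

We associate three nested sets with a small component $A$.
\begin{itemize}
\item The \textit{core} of $A$ consists of $V(A)$ and the flipped terminals of $A$.
\item The set $\load(A)$ consists of $V(A)$ and all $v$ such that the first terminal on the ascent of $v$ is a flipped terminal of $A$.
\item The set $\cell(A)$ consists of $V(A)$ and all $v$ such that the first terminal on the ascent of $v$ is a terminal of $A$.
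\end{itemize}
For each component $K$ of $F$ which is not small, let $\body(K)$ be the set of vertices of $K$ with no terminal on their ascent.

The cells and the nonempty bodies partition $V(G)$. Each of them is spanned by a tree in $\cR$, formed by the $T$-arcs of its terminals and the $F$-arcs of its other vertices. The only other edges of $\cR$ are the $F$-arcs of the holes. We call the $F$-arc of the hole of $A$, if there is one, the \textit{link} of $A$. If it ends in $\cell(A')$, we say that $A$ \textit{points to} $A'$. The hole of $A$ is \textit{idle} if $A$ points to itself. It is \textit{exposed} if there is no other terminal on its ascent. This description gives the following.

\begin{obs}\label{holeless}
A connected subgraph of $\cR$ containing no hole either lies within one load, or is a subtree of $F$ which avoids all terminals and all loads.
\end{obs}

We control the sizes of the cells with a condition of Hall type.

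\begin{definition}
A set $\cS$ of small components \textit{traps} a vertex $v$ if the ascent of $v$ meets a core, and its first core vertex, as well as every hole before that vertex, belongs to a member of $\cS$. A position is \textit{light} if every nonempty set $\cS$ traps fewer than $\mu|\cS|$ vertices.
\end{definition}

The set $\{A\}$ traps $\load(A)$, so in a light position every load has fewer than $\mu$ vertices. A position with no flipped vertex is light.

\begin{obs}\label{light}
A light position stays light if we append a hole to a list, turn a flipped last terminal into a hole, delete an exposed or idle hole, or declare an idle hole to be flipped.
\end{obs}

\begin{proof}
No set traps a new vertex. This is clear when a hole is appended. If a flipped terminal $x$ of $A$ becomes a hole, then a set which traps $v$ along an ascent passing through $x$ contains $A$, and trapped $v$ at $x$ before. No core vertex follows an exposed hole on an ascent. Finally, the next terminal after an idle hole of $A$ is a flipped terminal of $A$, so the last two operations on idle holes change nothing.
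\end{proof}

Next we explain how to undo flips. Let $X$ be the set of flipped vertices of a position, and suppose that $X$ is linearly ordered. For $S\subseteq X$, let $\cB(S)$ consist of the $F$-arcs of the vertices in $S$ and the $T$-arcs of all other vertices. Every directed cycle $Z$ of $\cB(S)$ meets $S$, since $T$ is a tree. To \textit{pop} $Z$ is to remove from $S$ the last vertex $x$ of $S\cap V(Z)$ in the order. We then say that $x$ is popped \textit{along} $Z$. Cycles are regarded as sets of arcs, so $Z$ determines $x$. The following is Wilson's cycle popping argument \cite{Wilson}.

\begin{lemma}\label{popping}
All maximal sequences of pops starting from $S$ pop the same cycles. In particular, for each $x\in X$ there is at most one cycle along which $x$ can be popped in a sequence starting from $X$.
\end{lemma}

\begin{proof}
We use induction on $|S|$. If two maximal sequences begin with the same cycle, we are done by induction. Suppose they begin with distinct cycles $Z_1$ and $Z_2$. These are vertex disjoint, since all out-degrees are at most one. So they can be popped in either order, with the same result $S'$. By induction, each of the two sequences pops exactly $Z_1$, $Z_2$ and the cycles of a maximal sequence starting from $S'$.
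\end{proof}

\begin{definition}
A position, together with an order on $X$, is \textit{reversible} if the following holds. Whenever a sequence of pops starting from $X$ pops $x$ along $Z$, and $x$ is not last in its list, $Z$ contains the $T$-arc of the next terminal in that list.
\end{definition}

To \textit{retract} a light reversible position, apply the following steps for as long as possible.
\begin{enumerate}
\item[(R1)] Delete an exposed or idle hole.
\item[(R2)] If the current blue digraph has a directed cycle, pop it and declare the popped vertex to be a hole.
\end{enumerate}
The steps (R2) form a sequence of pops starting from $X$. A vertex $x$ popped in (R2) is last in its current list. Indeed, if $x$ originally had a successor, then the $T$-arc of the successor is now blue, so the successor is no longer a terminal. Hence we always have a position, and it is light by Observation \ref{light}. The process ends, since each step deletes a hole or unflips a vertex. No cell grows during a retraction: deleting an exposed hole passes vertices from its cell to a body, and the other steps change no cell.

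We need one more operation.

\begin{definition}
Let $A$ be a small component without a hole. A \textit{bridge} to $A$ is an arc $(p,y)$ of $\cB$ from the core of another small component to the core of $A$. If the list of $A$ is empty, we also require that $(p,y)$ is the entry arc of $A$. To \textit{open} the bridge is to move it from $\cB$ to $\cR$ and regard it as the link of $A$.
\end{definition}

Opening a bridge does not alter the terminals, holes, cores, loads, cells, bodies or trapped sets. These are always those of the underlying position.

\subsection{Key lemmas}

Each hole allows us to turn one red edge blue. The first lemma chooses these edges, and is stated for arbitrary graphs. When $\cR$ is a forest, it is an instance of the multiple exchange property of matroid bases \cite{Greene}.

\begin{lemma}\label{split}
Let $\cB$ be a forest and $\cR$ a pseudoforest, on the same vertex set and with no common edge. Let $H\subseteq M$ be sets of vertices such that no component of $\cB$ contains two vertices of $M$. Suppose that every cycle of $\cR$ contains at least two vertices of $H$, and that
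\[v(J)<\mu|V(J)\cap H|\]
for every connected subgraph $J$ of $\cR$ which contains a cycle.

Then there is a set $Y\subseteq E(\cR)$ such that $\cB+Y$ and $\cR-Y$ are forests and the following holds. If a component $P$ of $\cR-Y$ contains more than one vertex of $M$, then it contains exactly two, it satisfies $v(P)<\mu|V(P)\cap H|$, and it lies in a component of $\cR$ which has a cycle.
\end{lemma}

\begin{proof}
Mark the vertices of $M$. At each step we choose a marked vertex, move from $\cR$ to $\cB$ an edge leaving its current $\cB$-component, and unmark the vertex. Then $\cB$ remains a forest, and the marked vertices remain in distinct components of $\cB$.

In the first phase we treat in turn each component $J$ of $\cR$ which has a cycle. Orient $J$ so that every vertex has out-degree one. For $g\in H\cap V(J)$, follow the arcs from $g$ for as long as they stay in the $\cB$-component of $g$, and let $g'$ be the last vertex reached. This walk stops, since the cycle contains two vertices of $H$. The vertices $g'$ are distinct, and at least two of them lie on the cycle. Deleting the arcs which leave them splits $J$ into trees $J_g$, where $J_g$ is directed towards $g'$ and $V(J_g)\cap H=\{g\}$. Say that $f$ \textit{precedes} $g$ if the arc leaving $f'$ ends in $J_g$.

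We claim that there is an $h\in H\cap V(J)$, with $h'$ on the cycle, such that
\begin{equation}\label{choice}
v(J_h)<\mu\qquad\text{and}\qquad v(J_h)+v(J_f)<2\mu\quad\text{for every $f$ which precedes $h$.}
\end{equation}
Otherwise, for each $h$ with $h'$ on the cycle and $v(J_h)<\mu$, choose $f(h)$ preceding $h$ with $v(J_h)+v(J_{f(h)})\ge2\mu$. The pairs $\{h,f(h)\}$ are disjoint, since $v(J_{f(h)})>\mu$ and $f(h)$ precedes only one vertex. Take all trees $J_h$ with $h'$ on the cycle, all trees $J_{f(h)}$, and the arcs between them. This subgraph is connected, contains the cycle, and has at least $\mu$ vertices for each vertex of $H$ in it. This contradiction proves the claim.

Move the arc leaving $h'$ to $\cB$, and unmark $h$. Now $J$ has become a tree directed towards $h'$.

In the second phase, while some red tree has two marked vertices, root it at one of them. For each other marked vertex $g$ in it, walk from $g$ towards the root for as long as we stay in the $\cB$-component of $g$. Choose $g$ whose walk stops farthest from the root, say at $g^*$. No other marked vertex lies in the subtree below $g^*$, as its walk would stop before reaching $g^*$. Move the edge from $g^*$ towards the root to $\cB$, and unmark $g$.

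At the end, each red component $P$ contains at most one vertex which was still marked after the first phase. So if $P$ contains more than one vertex of $M$, then it contains exactly two, and one of them is the vertex $h$ unmarked in some $J$ during the first phase. For $g\in H\cap V(J)$, no edge on the walk from $g$ to $g'$ is ever moved, since this walk lies in one component of $\cB$. Hence $P$ contains $h'$. If $P$ meets $J_f$, then it contains $f'$, and so it contains $f$. Thus either $V(P)\subseteq V(J_h)$, or $V(P)\subseteq V(J_h)\cup V(J_f)$ for some $f\in V(P)$ which precedes $h$. Now \eqref{choice} gives $v(P)<\mu|V(P)\cap H|$.
\end{proof}

The next lemma says that a light position with no blue cycle gives an improvement, unless some body is too big to be joined to a cell.

\begin{lemma}\label{key}
Consider a light position with no idle hole, possibly with one bridge opened. Suppose that there is at least one terminal or an opened bridge, and that $\cB$ has no directed cycle. Then some small component $A$ has an exposed hole lying in a large component $K\ne R$, such that
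\[|\body(K)|+|\cell(A)|\ge m(K)+1.\]
\end{lemma}

\begin{proof}
Suppose not. We will construct an improvement. Let $H$ consist of the holes, together with the tail $p$ of the bridge if one is opened. Then $\cB$ is a forest, and each of its components contains exactly one vertex of $H\cup\{r\}$. Let $U$ be the set of vertices outside the component of $r$.

\medskip
\textbf{Step 1:} $\cR$ and $H$ satisfy the hypotheses of Lemma \ref{split}.

Contract the trees spanning the cells and bodies. Only the links remain, and at most one leaves each contracted vertex, so $\cR$ is a pseudoforest. No link becomes a loop, and the tails of the links are distinct vertices of $H$. So every cycle contains at least two vertices of $H$.

Let $J\subseteq\cR$ be connected and contain a cycle, and let $\cS$ be the set of small components whose cells meet $J$. After the contraction, $J$ is still connected and contains a cycle, so it has at least as many edges as vertices. Hence $J$ meets no body and contains the link of every member of $\cS$. In particular $|V(J)\cap H|\ge|\cS|$. Moreover, on the ascent of a hole of a member of $\cS$ there is a next terminal, and it belongs to a member of $\cS$. So $\cS$ traps every vertex of $J$, and $v(J)<\mu|\cS|\le\mu|V(J)\cap H|$.

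\medskip
\textbf{Step 2:} Let $P$ be a subtree of $\cR$ with exactly one vertex in $H$. Then either $v(P)<N$, or $P$ contains both the centre of a large component $K$ and an exposed hole in $K$. In the latter case, $v(P)\le m(K)$ if $K\ne R$.

If the vertex is $p$, then $P$ lies in the union of two loads by Observation \ref{holeless}, and $v(P)\le n$. So let it be the hole $h$ of $A$, lying in $K$. Apply Observation \ref{holeless} to the components of $P-h$. All of them lie in $\cell(A)$, except possibly one which is attached by the link of $A$. If this one lies in some $\load(A')$, then $\{A,A'\}$ traps $V(P)$, and $v(P)\le n$. Otherwise $P-\load(A)$ is a subtree of $K$ whose only terminal is $h$. If this subtree avoids $z_K$, then $v(P)\le N/2+n/2<N$. If it contains $z_K$, then $h$ is exposed and $V(P)\subseteq\body(K)\cup\cell(A)$. For $K\ne R$, this set has at most $m(K)$ vertices by our assumption.

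\medskip
\textbf{Step 3:} The construction.

Let $i$ be least such that $R_i$ meets $U$ or contains a flipped vertex. This index exists, and none of $R_1,\dots,R_{i-1}$ contains a terminal or $p$. If a small component $R_l$ has a nonempty list or receives the bridge, then $u_l$ is a terminal or equals $p$, and so $l>i$. It follows that $R_1,\dots,R_{i-1}$ are components of $\cR$. Their vertices lie outside $U$ and keep their $T$-arcs in $\cB$. We distinguish three cases.

\textbf{Case 1:} $w_i\in U$. Then $i\ge2$. Add an auxiliary edge $w_ir$ to $\cB$, and put $M=H$.

\textbf{Case 2:} $w_i\notin U$, and $R_i$ contains neither a terminal nor $p$. Then $R_i$ is a component of $\cR$ which meets $U$, so it has an edge with exactly one end in $U$. Move this edge to $\cB$, and put $M=H$.

\textbf{Case 3:} $w_i\notin U$, and $R_i$ contains a terminal or $p$. Put $M=H\cup\{w_i\}$.

In each case $\cB$ is a forest with the vertices of $M$ in distinct components. Move the set $Y$ given by Lemma \ref{split} to $\cB$. Since $\cB\cup\cR$ contains $T$, we can move further red edges until $\cB$ is a spanning tree. Direct this tree towards $r$, delete the auxiliary edge in Case 1, and call the result $T'$. Let $F'$ be the remaining red forest. We replace $T$ and $F$ by $T'$ and $F'$, and keep the other blue graphs.

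\medskip
\textbf{Step 4:} This is an $i$-improvement.

The $\cB$-component of $r$ is contained in $T'$, with the same orientation. In particular, no red edge with both ends outside $U$ has been moved. This gives (I2), and in Case 1 it gives (I3)(b). In Case 2, (I3)(a) is clear.

In Case 3, let $P$ be the component of $\cR-Y$ containing $w_i$. Suppose first that $R_i$ is large. Then it contains a terminal, because $p$ lies in a core. If $P$ meets $H$, then $v(P)<\mu$ by Lemma \ref{split}. If not, then by Observation \ref{holeless}, $P$ lies in a load or is a proper subtree of $R_i$. Either way $v(P)<v(R_i)$. Suppose next that $R_i$ is small. Then it contains $p$, its list is empty, and it has no link. So its component in $\cR$ is a tree, and $P$ avoids $H$ by Lemma \ref{split}. Hence $P\subseteq R_i-p$. This proves (I3)(a) in Case 3.

For (I1), let $P$ be any component of $\cR-Y$. If $P$ contains two vertices of $M$, then $v(P)<2\mu$, so $v(P)<N$. Assume that it contains at most one. If $P$ avoids $H$, then it lies in a load or in a component of $F$. Otherwise Step 2 applies. Its second alternative cannot occur with $K=R$, since a hole in $R$ puts us in Case 3 with $r\in M$. We conclude that $v(P)\le N$, and that if equality holds, then $P$ contains the centre of a component of $F$ with $N$ vertices. The same is then true of the components of $F'$. So the number of components with $N$ vertices has not increased. If $i=1$ it has decreased, since by (I3)(a) the component of $r$ now has fewer than $N$ vertices.

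This contradicts Lemma \ref{noimprovement}.
\end{proof}

We now flip as much as we can. Call a position \textit{complete} if every member of $\cC_b$ has a hole. The entry arc of each $A\in\cC_b$ has its tail in a large component. Otherwise it would be a bridge in the position with no terminals, and opening it would contradict Lemma \ref{key}. Taking these tails as holes gives a complete, light, reversible position. Among all such positions, fix one with as many terminals as possible, and call it $\Pi$.

\begin{lemma}\label{maximal}
Let $x$ be a hole of $\Pi$ which is not a centre $z_K$. Then the position $\Pi'$ obtained by declaring $x$ to be flipped is not light.
\end{lemma}

\begin{proof}
Suppose that $\Pi'$ is light. Let $x$ be a terminal of $A$, and let $X$ be the ordered set of flipped vertices of $\Pi$. Order $X\cup\{x\}$ by putting $x$ last.

We first check that $\Pi'$ is reversible. Starting from $X\cup\{x\}$, pop cycles avoiding $x$ for as long as possible. These pops are also valid starting from $X$. If a cycle remains, pop it. This removes $x$ and leaves a set reachable from $X$, from which we continue to a maximal sequence. In this sequence, every vertex other than $x$ which is popped is popped along the same cycle as it is when we start from $X$. By Lemma \ref{popping} this holds in every sequence, so $\Pi'$ is reversible.

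Retract $\Pi'$, but never pop a cycle through $x$. We reach a light position $\Pi''$ with no exposed or idle hole, in which the list of $A$ is unchanged and every blue cycle passes through $x$. By Lemma \ref{key}, there is a blue cycle $Z$. It is unique, and it lies in $W$, because no $T$-arc or $F$-arc leaves $W$. Following $Z$ from $x$, we stay in the large component containing $x$ until we reach a vertex which is not flipped. This vertex is outside the core of $A$. Hence $Z$ has an arc $(p,y)$ with $y$ in the core of $A$ and $p$ outside it.

If $p$ lies in another core of $\Pi''$, then $(p,y)$ is a bridge. Opening it destroys the only blue cycle, contrary to Lemma \ref{key}. So $p$ lies in a large component, and $(p,y)$ is its $T$-arc. In $\Pi'$, the $T$-arc of a terminal of any $A'$ ends in the core of $A'$, and all terminals of $A$ lie in the core of $A$. Therefore $p$ is not a terminal of $\Pi'$.

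Append $p$, as a hole, to the list of $A$ in $\Pi'$. The new position is complete, and is light by Observation \ref{light}. By Lemma \ref{popping}, $x$ can only be popped along $Z$, which contains the $T$-arc of $p$. So the new position is reversible. It has more terminals than $\Pi$, a contradiction.
\end{proof}

\subsection{Paying for the small components}

We say that $A'$ \textit{leads to} $A$ in $\Pi$ if there is a sequence from $A'$ to $A$ in which each term points to the next. Every $A$ leads to itself. The \textit{surplus} of $A\in\cC_b$ is
\[\sigma(A)=\sum_{A'\text{ leads to }A}\big(|\cell(A')|-\mu\big).\]

\begin{lemma}\label{surplus}
In $\Pi$, the relation ``points to'' has no directed cycle, and $\sigma(A)\ge0$ for every $A\in\cC_b$ whose hole is not a centre $z_K$.
\end{lemma}

\begin{proof}
There is no idle hole, by Observation \ref{light} and Lemma \ref{maximal}. Suppose that two or more small components point to one another in a cycle, and retract $\Pi$. As long as all of their holes are present, their lists are unchanged, so none of these holes is exposed or idle. Hence none of them is ever deleted. The final position has terminals, but no exposed or idle hole and no blue cycle. This contradicts Lemma \ref{key}.

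Suppose that the second assertion fails for $A$. A component which points to another does not have a centre as its hole. So we can choose $A$ such that $\sigma(A')\ge0$ for all $A'\ne A$ leading to $A$. We show that flipping the hole of $A$ gives a light position, contrary to Lemma \ref{maximal}.

A set $\cS$ not containing $A$ traps the same vertices as before. So let $A\in\cS$. Let $\cS_1$ consist of the members of $\cS$ which lead to $A$ through members of $\cS$, and put $\cS_2=\cS\setminus\cS_1$. Then
\[\sum_{A'\in\cS_1}\big(|\cell(A')|-\mu\big)=\sigma(A)-\sum_{A''}\sigma(A'')<0,\]
where $A''$ ranges over the components outside $\cS_1$ which point to a member of $\cS_1$. Every vertex $v$ trapped by $\cS$ lies in the cell of a member of $\cS$. Suppose that this member is in $\cS_2$. The terminals on the ascent of $v$, up to the first core vertex, belong to members of $\cS$ each of which points to the next. None of these members can be in $\cS_1$. Hence $v$ was trapped by $\cS_2$ in $\Pi$. In total, $\cS$ traps fewer than $\mu|\cS_1|+\mu|\cS_2|$ vertices.
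\end{proof}

We can now prove the counterpart of Lemma \ref{pseudocount} for the tree $T=B_b$.

\begin{lemma}\label{treecount}
We have $\displaystyle\sum_{A\in\cC_b}(\mu-v(A))\le\sum_{K\ne R\text{ large}}\kappa(K)$.
\end{lemma}

\begin{proof}
For a large component $K$, let $\mathcal E(K)$ be the set of small components whose hole in $\Pi$ is exposed and lies in $K$. Put
\[s(K)=|\body(K)|+\sum_{A\in\mathcal E(K)}\sigma(A).\]
By Lemma \ref{surplus}, each member of $\cC_b$ leads to exactly one component with an exposed hole. The bodies of the large components and the cells of the members of $\cC_b$ partition the vertices of all these components. Therefore
\begin{equation}\label{total}
\sum_{K\text{ large}}s(K)=\sum_{K\text{ large}}v(K)-\sum_{A\in\cC_b}(\mu-v(A)).
\end{equation}
If $K$ contains no terminal, then $s(K)=v(K)$. We show that if $K$ contains a terminal, then $K\ne R$ and $s(K)\ge m(K)+1-\mu$. As $m(K)+1-\mu\ge v(K)-\kappa(K)$, the lemma then follows from \eqref{total}.

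Retract $\Pi$, but never delete an exposed hole in $K$. The terminals in $K$ which have no other terminal on their ascent are never deleted, so $\body(K)$ does not change. Lemma \ref{key} applies to the final position, and all of its exposed holes lie in $K$. So $K\ne R$, and some $A$ has an exposed hole $h$ in $K$ with
\[|\body(K)|+|\cell'(A)|\ge m(K)+1,\]
where $\cell'(A)$ is the cell of $A$ in the final position. Note that $h$ has no other terminal on its ascent in $\Pi$ either, since the last such terminal would have survived. In particular, $z_K$ is not a hole of $\Pi$ unless $z_K=h$.

\textbf{Case 1:} $h$ is a hole of $\Pi$.

Then $A\in\mathcal E(K)$. By Lemma \ref{surplus}, the other members of $\mathcal E(K)$ and the components pointing to $A$ all have nonnegative surplus. Cells do not grow during a retraction, so
\[s(K)\ge|\body(K)|+|\cell(A)|-\mu\ge m(K)+1-\mu.\]

\textbf{Case 2:} $h$ is flipped in $\Pi$.

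Then the original hole of $A$ was deleted at some point. At that moment the cell of $A$ became equal to its load, so $|\cell'(A)|<\mu$. By Lemma \ref{surplus}, all members of $\mathcal E(K)$ have nonnegative surplus. Hence $s(K)\ge|\body(K)|>m(K)+1-\mu$.
\end{proof}

It remains to add up the inequalities for the $k$ blue graphs.

\begin{proof}[Proof of Theorem \ref{main}]
Every large component $K$ satisfies $k\kappa(K)\le v(K)-\mu$. This is clear if $\kappa(K)=0$. Otherwise, with $a=m(K)-v(K)\ge0$, we have
\[k\kappa(K)=k(\mu-1-a)\le n-\mu-a\le v(K)-\mu.\]
Also $\kappa(R)=\mu-1$. Every small component belongs to exactly one $\cC_b$. Summing Lemma \ref{treecount} over $b\le j$ and Lemma \ref{pseudocount} over $b>j$ gives
\[\sum_{A\text{ small}}(\mu-v(A))\le(k-j)(\mu-1)+\sum_{K\ne R\text{ large}}(v(K)-\mu).\]
Since $v(R)\ge d+2$, it follows that
\[|W|\ge d+2+(t-1)\mu-(k-j)(\mu-1).\]
No blue arc leaves $W$. So the induced subgraph $G[W]$ has $k|W|-j$ blue edges, and it has $|W|-t$ red edges. Therefore
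\begin{align*}
\beta(G[W])&=(k+d+1)(j+t)-(k+1)|W|\\
&\le(k+d+1)(j+1)-(k+1)(d+2)+(k-j)d\\
&=(k+1)(j-1).
\end{align*}
This contradicts the hypothesis on $G$, and the theorem follows.
\end{proof}

\end{document}
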